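# Sharp rigidity for the Caffarelli–Kohn–Nirenberg p-Laplace equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the positive solutions of $-\operatorname{div}(|x|^{-ap}|\nabla u|^{p-2}\nabla u)=|x|^{-bq}u^{q-1}$ in $\mathbb R^d$ up to and including the symmetry-breaking threshold: they are the explicit radial ones. This holds for $d\ge5$ and $1+\frac1{8d}\le p<d$, and for all $1<p<d$ when $d$ is large. No minimality, symmetry or condition at infinity is assumed. Sharp rigidity was previously known only for $p=2$. The main tool is a pointwise inequality on hypersurfaces that compensates for negative Bakry–Émery curvature. It also yields an Alexandrov theorem for two power weights.

## 1. Introduction

Badiale, Guida and Rolando [1, 2] solve $p$-Laplace equations with singular or vanishing radial weights by restricting to radial functions. This raises a basic question: **when are the radial solutions the only positive ones?** We study it for the scale-invariant model

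$$-\operatorname{div}\big(|x|^{-ap}|\nabla u|^{p-2}\nabla u\big)=|x|^{-bq}u^{q-1}\quad\text{in }\mathbb R^d\setminus\{0\},\tag{1}$$

the Euler–Lagrange equation of the Caffarelli–Kohn–Nirenberg inequality. Throughout, $1<p<d$, $a<\frac{d-p}p$, $a<b<a+1$, $p'=\frac p{p-1}$, and

$$n=\frac d{1+a-b}>d,\qquad q=\frac{np}{n-p},\qquad \alpha=\frac{d-p-ap}{n-p}.$$

For $a=0$, $q$ is the exponent that separates the two compactness ranges in [1, Example 3.2].

By a *solution* we mean a weak solution $u\in W^{1,p}_{\rm loc}(\mathbb R^d\setminus\{0\})$ with $u\ge0$, $u\not\equiv0$, and

$$\int_{|x|<1}|x|^{-bq}u^q\,dx<\infty.\tag{2}$$

Some condition at the origin is needed, because a multiple of $|x|^{-(d-p-ap)/p}$ satisfies (1). The following functions are solutions:

$$u_t(x)=\Big[n\alpha^p\Big(\frac{n-p}{p-1}\Big)^{p-1}\Big]^{\frac1{q-p}}\Big(\frac t{1+(t|x|^\alpha)^{p'}}\Big)^{\frac{n-p}p},\qquad t>0.$$

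The expected range of uniqueness is the Felli–Schneider range

$$\alpha^2\le\frac{d-1}{n-1}.\tag{FS}$$

### Previous results

- If (FS) fails, the minimizers of the Caffarelli–Kohn–Nirenberg quotient exist and are nonradial, so (1) has nonradial solutions. This is due to Felli and Schneider [3] for $p=2$ and to Caldiroli and Musina [4] in general.
- For $p=2$, Dolbeault, Esteban and Loss [5] proved that under (FS) every finite-energy solution is some $u_t$.
- For general $p$, Fan, Li and Zhang [6] recently proved that under (FS) all *minimizers* are radial. Their rearrangement argument does not apply to other solutions.
- For general $p$, Ciraolo and Corso [7] classified finite-energy solutions in the smaller range $\alpha^2\le\frac{d-2}{n-2}$, under a further restriction on the parameters. This is the range of nonnegative Bakry–Émery curvature.
- Without finite energy, Ciraolo and Polvara [8] treated that smaller range for $p=2$ and $\frac52<n\le5$. The unweighted case $a=b=0$, which is not considered here, was settled by Zhang [9].

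### New results

We use the dimensional condition

$$d\ge5,\qquad\text{or}\qquad d\in\{3,4\}\text{ and }n\ge10.\tag{A}$$

**Theorem 1.** *There is an absolute constant $d_0$ such that every solution of (1) equals $u_t$ for some $t>0$ in each of the following cases:*

1. *(FS) holds and $d\ge d_0$, with $1<p<d$ arbitrary;*
2. *(FS) and (A) hold, and $p\ge1+\frac1{8d}$;*
3. *$\alpha^2\le\frac{d-2}{n-2}$, with $1<p<d$ arbitrary.*

By [4], condition (FS) is optimal in cases 1 and 2. For those $d,n,p$, **all solutions are radial if and only if (FS) holds.**

Case 3 covers the equation of [1] with $V=0$ and a Hardy–Sobolev weight, $-\Delta_pu=|x|^{-bq}u^{q-1}$, for all $d\ge3$, $1<p<d$ and $0<b<1$. Indeed, for $a=0$ we have $\alpha<1$ and
$$\alpha^2(n-2)=\alpha(d-2)+\alpha(1-\alpha)(2-p)\le d-2.$$

**Theorem 2.** *Let $n>d$ and $\alpha>0$ satisfy (FS) and (A). Let $\Omega\subset\mathbb R^d$ be a nonempty bounded smooth open set with $0\notin\partial\Omega$. If $\Omega$ is stationary for $\int_{\partial\Omega}|x|^{\alpha(n-1)-d+1}$ at fixed $\int_\Omega|x|^{\alpha n-d}$, then $\Omega$ is a ball centered at the origin.*

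In [6] this conclusion is proved for minimizers and for stationary radial graphs.

**What remains open.** In the band $\frac{d-2}{n-2}<\alpha^2\le\frac{d-1}{n-1}$, Theorem 1 does not cover the low dimensions excluded by (A), or $p<1+\frac1{8d}$ when $d<d_0$. We do not compute $d_0$.

**Method.** We use the cone formulation of [5, 7] and the Obata-type vector field of [10, 7], multiplied by a power of the $P$-function as in Ou [11]. In [5], the negative curvature is absorbed by integrating by parts on centered spheres. We integrate by parts on the *level sets of the solution* instead. This reduces the problem to a geometric inequality that does not involve $p$ (Lemma 4). For $p$ very close to $1$, a further multiplier is needed (Section 5).

## 2. The cone and a priori estimates

Set
$$m=d-1,\quad D=n-1,\quad \lambda=1-\frac mD,\quad K=\alpha^{-2},\quad K_0=\frac Dm,\quad \kappa=\frac{n-p}p,\quad s=\frac1{p-1}.$$
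Then (FS) reads $K\ge K_0$.

Put $r=|x|^\alpha$. Equip $\mathbb R^d\setminus\{0\}$ with the metric and measure
$$\mathbf g=dr^2+\alpha^2r^2g_{S^m}=\alpha^2|x|^{2\alpha-2}dx^2,\qquad d\mu=r^{n-d}\,d\mathrm{vol}_{\mathbf g}.$$
From now on, gradients and norms refer to $\mathbf g$, and $\operatorname{div}_\mu$ is the divergence with respect to $\mu$. On this cone,

$$\nabla(r\partial_r)=I,\qquad \operatorname{Ric}=\frac{(m-1)(K-1)}{r^2}(\mathbf g-dr^2).\tag{3}$$

Since $d-p-ap=\alpha(n-p)$ and $d-bq=\alpha n$, equation (1) becomes
$$-\alpha^p\mathcal Lu=u^{q-1},\qquad \mathcal Lu=\operatorname{div}_\mu(|\nabla u|^{p-2}\nabla u).$$

Because $q<\frac{dp}{d-p}$, the local theory [12, 13] applies away from the origin. Solutions are positive and locally $C^1$ with Hölder gradient, and they are smooth where $\nabla u\ne0$.

Define $v$ by $u=C_0v^{-\kappa}$, where $C_0^{q-p}=\alpha^p\kappa^{p-1}n/p'$. Let $X=|\nabla v|^{p-2}\nabla v$ and $\xi=|X|$. The equation becomes

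$$\operatorname{div}_\mu X=nP,\qquad P=\frac{1+\xi^{p'}}{p'v}.\tag{4}$$

**Lemma 3.** *For every solution, $v\ge r/C$, $|\nabla v|\le Cv/r$, and $\xi\in W^{1,2}_{\rm loc}(\mathbb R^d\setminus\{0\})$. Moreover, for every $\varepsilon>0$ we have $v\ge r^\varepsilon/C_\varepsilon$ on $\{r\le1\}$.*

*Proof.* We first show $u\le Cr^{-\kappa}$ by the standard blow-up argument (compare [14]). The equation is invariant under $u\mapsto t^{\alpha\kappa}u(t\,\cdot)$, so it suffices to bound all solutions uniformly on $|x|=1$.

Suppose a sequence $u_i$ is unbounded there. Let $x_i$ maximize $\operatorname{dist}(x,\partial\mathcal A)\,u_i(x)^{1/\kappa}$ on $\mathcal A=\{\frac12\le|x|\le2\}$, with Euclidean distance. The maxima $M_i$ tend to infinity. The functions
$$z\mapsto u_i\big(x_i+u_i(x_i)^{-1/\kappa}z\big)/u_i(x_i)$$
equal $1$ at $0$ and are at most $2^\kappa$ on $|z|\le M_i/2$. By [13], a subsequence converges to a nontrivial nonnegative entire solution of the Euclidean equation $-\Delta_pw=C'w^{q-1}$, with $C'>0$. Serrin and Zou [10] proved that no such solution exists for $p<q<\frac{dp}{d-p}$.

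Thus $u\le Cr^{-\kappa}$, that is, $u^{q-p}\le Cr^{-p}$. Harnack's inequality [12] and the gradient estimate [13] therefore hold uniformly on dyadic annuli, and give $r|\nabla u|\le Cu$. Harnack's inequality and (2) also give $r^\kappa u\to0$ as $r\to0$.

Fix $0<\varepsilon<\kappa$ and let $h=r^{-\varepsilon}+tr^{-\kappa}$ with $t>0$. Since $rh''\le(\kappa+1)|h'|$ and $r|h'|\ge\varepsilon h$,
$$-\mathcal Lh\ge\big(D-(p-1)(\kappa+1)\big)\frac{|h'|^{p-1}}r\ge\kappa\varepsilon^{p-1}r^{-p}h^{p-1}.$$
Choose $r_0$ so that $-\mathcal Lu<\kappa\varepsilon^{p-1}r^{-p}u^{p-1}$ for $r\le r_0$. At an interior maximum of $u/h$ in $\{0<r<r_0\}$ we would have $\nabla u\neq0$, so $u$ would be smooth there. Comparing Hessians would contradict these two inequalities.

Since $u/h\to0$ at the origin, it follows that $u\le h\,r_0^\varepsilon\max_{r=r_0}u$. Letting $t\to0$ gives $u\le C_\varepsilon r^{-\varepsilon}$ near the origin.

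Finally, the Euclidean $p$-Laplacian of $u$ is locally bounded away from $0$. Hence the Euclidean field $|\nabla u|^{p-2}\nabla u$ is in $W^{1,2}_{\rm loc}$ by [15]. Its norm differs from $\xi$ by a positive $C^1$ factor. ∎

## 3. An inequality on hypersurfaces

Let $d\ge3$. Let $S$ be a hypersurface of the cone, with unit normal $\nu$ and shape operator $A=\nabla\nu|_{TS}$. Write $\partial_r=c\nu+U$ with $U$ tangent to $S$, and put $y=|U|$, so that $c^2+y^2=1$. Define
$$B=rA-cI,\qquad T=\operatorname{tr}B,\qquad N=\frac{TI-B}{m-1}.$$
The weighted mean curvature is $H=\operatorname{tr}A+(n-d)c/r=(T+Dc)/r$.

Bochner's formula will produce the quantity
$$Q=|B|^2-\frac{T^2}D+\big[(m-1)K-(D-1)\big]y^2.$$
At $K=K_0$ the last term equals $-\lambda K_0y^2$, so $Q$ can be negative. We correct it by a divergence. For a tangent field $W$, set
$$\mathcal DW=r^{2-(n-d)}\operatorname{div}_S(r^{n-d-1}W)=r\operatorname{div}_SW+(n-d-1)\langle W,U\rangle.$$

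**Lemma 4.** *Assume (FS) and (A), and let $\Theta=d$. There is a tangent field $W$, given by a smooth expression in $c,U,B$ that does not depend on $S$, such that*
$$Q+\mathcal DW\ge\Theta|W|^2,$$
*with strict inequality where $y\ne0$. If $m\ge100$, the same holds with $\Theta=D$.*

*Proof.* From (3),
$$r\nabla^Sc=BU,\qquad r\nabla^SU=y^2I-U\otimes U-cB.$$
The Codazzi equation gives
$$\operatorname{div}_SA-\nabla^S\operatorname{tr}A=\operatorname{Ric}(\nu)^\top=-(m-1)(K-1)r^{-2}cU.$$
Since $N=\frac r{m-1}(\operatorname{tr}A\,I-A)-cI$, we obtain $r\operatorname{div}_SN=NU+KcU-BU$.

At a given point write $U=ye_1$ with $|e_1|=1$. In the splitting $\mathbb Re_1\oplus e_1^\perp$, write
$$B=\begin{pmatrix}\beta+w&j^{\mathsf T}\\ j&\beta I+E\end{pmatrix},\qquad \operatorname{tr}E=0.$$
Then $T=\operatorname{tr}N=m\beta+w$ and $Ne_1=\beta e_1-\frac j{m-1}$. The formulas above yield

$$\mathcal DU=(D-2)y^2-cT,\qquad \mathcal D(NU)=y^2\big(Kc+(D-2)\beta\big)-c\,\frac{T^2-|B|^2}{m-1}.\tag{5}$$

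We also have
$$\frac{T^2-|B|^2}{m-1}=2w\beta+m\beta^2-\frac{2|j|^2+|E|^2}{m-1},$$
$$|B|^2-\frac{T^2}D=\frac{D-1}Dw^2+\lambda(2w\beta+m\beta^2)+2|j|^2+|E|^2.$$

Let
$$\gamma=\frac{D-2}{m+2},\qquad z=\gamma y,\qquad \Lambda=\frac{K_0}{\gamma^2},\qquad G=cNU+\gamma y^2U.$$
The choice of $\gamma$ cancels the terms $cy^2\beta$ in $\mathcal DG$, leaving
$$\mathcal DG=c^2(Ky^2-2w\beta-m\beta^2)+y^2\big[\beta^2+w\beta-3\gamma cw+(m+2)z^2\big]+\frac{c^2(2|j|^2+|E|^2)-y^2|j|^2}{m-1}.$$

We take $W=\lambda\psi G$, where $\psi=\psi(y^2)>0$ is chosen below. The quantity $Q+\mathcal DW$ is nondecreasing in $K$, so we may replace $K$ by $K_0$. Dropping some nonnegative terms in $|j|^2$ and $|E|^2$, we get

$$\begin{aligned}Q+\mathcal DW-\Theta|W|^2\ge{}&\tfrac{D-1}Dw^2+\lambda(1-\psi c^2)(2w\beta+m\beta^2-\Lambda z^2)\\&+\lambda\psi y^2\big[\beta^2+w\beta-3\gamma cw+(m+2)z^2\big]\\&-2\lambda\psi'cy^2(\beta+w)(c\beta+yz)\\&-\Theta\lambda^2\psi^2y^2(c\beta+yz)^2+J_0|j|^2,\end{aligned}\tag{6}$$

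where
$$J_0=2-\frac{\lambda y^2(\psi-2\psi'c^2)}{m-1}-\frac{\Theta\lambda^2\psi^2c^2y^2}{(m-1)^2}.$$
In Cases I and II below, $\Theta=d$, $\lambda\psi\le1$ and $\psi'\ge0$. Hence $J_0\ge2-1-\frac34>0$ there.

**Case I: (A) holds, and $D>5$ if $m=4$.** Take $\psi=1$. Minimizing over $w$ bounds (6) below by $\lambda y^2\Phi$, where
$$\Phi=d\beta^2+(m+2-\Lambda)z^2-\frac{9D\lambda}{4(D-1)}(y\beta-cz)^2-d\lambda(c\beta+yz)^2.$$
Now $\frac{9D}{4(D-1)}\le3\le d$ and $(y\beta-cz)^2+(c\beta+yz)^2=\beta^2+z^2$. Therefore
$$\Phi\ge d(1-\lambda)\beta^2+(m+2-\Lambda-d\lambda)z^2.$$
The last coefficient is positive exactly when
$$\big(D+m(m+1)\big)(1-2/D)^2>(m+2)^2/m.$$
The left side increases with $D$. For $m\ge5$ the inequality holds at $D=m$, because $(m-2)^2>m+2$. For $m=4$ there is equality at $D=5$. For $m=2,3$ it holds at $D=9$. This settles Case I.

**Case II: $m=4$ and $4<D\le5$.** Write $x=y^2$ and take $\psi=1+\frac23x$. Let $t=5\lambda\in(0,1]$. Then $\frac{D\lambda}{4(D-1)}\le\frac t{15}$. Also, by convexity, $\Lambda=\frac{45(5-t)}{(5+t)^2}\le9-4t$.

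Minimizing over $w$ bounds (6) below by $\lambda y^2\Phi_t$, where
$$\begin{aligned}\Phi_t={}&\big(1+\tfrac{14}3x\big)\beta^2-\tfrac43cy\beta z+\big(6+4x-(9-4t)\tfrac{1+2x}3\big)z^2\\&-\tfrac t{135}\big((1+10x)y\beta-(9+10x)cz\big)^2-t\psi^2(c\beta+yz)^2.\end{aligned}$$
This is affine in $t$, so it suffices to check $t=0$ and $t=1$. Clearly $\Phi_0\ge\beta^2+z^2-\frac23|\beta z|$.

For $\Phi_1$ we use $\psi^2c^2\le1+\frac x3$, $\psi\le\frac53$, $|c|\le1-\frac x2$ and $(9+10x)|c|\le11$. They give the following bounds.

- The coefficient of $\beta^2$ is at least $(\frac{13}3-\frac{121}{135})x\ge\frac{10}3y^2$.
- The coefficient of $z^2$ is at least $\frac{20}9-\frac{121}{135}>\frac54$.
- The coefficient of $y\beta z$ is $c\big[\frac2{135}(1+10x)(9+10x)-\frac43-2\psi^2\big]$. Its modulus is at most $(1-\frac x2)(\frac43+2\psi^2)=\frac{10}3+x-\frac49x^2-\frac49x^3<4$.

Hence $\Phi_1\ge\frac{10}3y^2\beta^2-4|y\beta z|+\frac54z^2\ge\frac1{20}z^2$.

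**Case III: $m\ge100$ and $\Theta=D$.** Take $\psi=(1+\ell y^2)^{-1}$ with $\ell=D/8$. Then
$$1-\psi c^2=(1+\ell)\psi y^2,\quad \psi'=-\ell\psi^2,\quad \ell\psi y^2\le1,\quad 2\ell\psi y\le\sqrt\ell,\quad (1+\ell)\Lambda\le\tfrac m2.$$
In particular $J_0\ge2-\frac3{m-1}-\frac8{(m-1)^2}>0$.

The terms of (6) containing neither $w$ nor $j$ sum to at least
$$\lambda\psi y^2\big[m\ell\beta^2+\tfrac m2z^2-\sqrt\ell\,|\beta z|-16(\ell\beta^2+z^2)\big].$$
The coefficient of $w$ has modulus at most $5\lambda\psi y^2(\ell|\beta|+\gamma)$. Minimizing over $w$ therefore loses at most $25\lambda\psi y^2(\ell\beta^2+z^2)$. So (6) is at least $(\frac m2-42)\lambda\psi y^2(\ell\beta^2+z^2)$. ∎

## 4. The divergence identity

### 4.1 The identity

For the moment, let $v$ be any smooth function without critical points. Put $X=|\nabla v|^{p-2}\nabla v=\xi\nu$ and *define* $P=\frac1n\operatorname{div}_\mu X$. We apply the notation of Section 3 to the level sets of $v$.

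Define scalars $e,\rho$ and a tangent field $Z$ by
$$\frac r\xi(\nabla\xi-P\nu)=e\nu+Z,\qquad \rho=\frac{rP}\xi.$$
Since $|\nabla v|=\xi^s$, we have $r\nabla_\nu\nu=sZ$. Since $nP=\partial_\nu\xi+\xi H$, we have

$$T+e=D(\rho-c).\tag{7}$$

For a smooth field $W$ tangent to the level sets, put
$$V_0=\nabla_XX-PX+\frac{\xi^2}rW=\frac{\xi^2}r(e\nu+sZ+W).$$

**Lemma 5.** *We have*
$$\operatorname{div}_\mu V_0=D\langle X,\nabla P\rangle+\frac{\xi^2}{r^2}\Big[\frac nDe^2+2s|Z|^2+(2-s)\langle Z,W\rangle+Q+\mathcal DW\Big].$$

*Proof.* Bochner's formula for vector fields states
$$\operatorname{div}_\mu(\nabla_XX)=\operatorname{tr}\big((\nabla X)^2\big)+\langle X,\nabla\operatorname{div}_\mu X\rangle+\operatorname{Ric}_\mu(X,X),$$
where $\operatorname{Ric}_\mu=\operatorname{Ric}-(n-d)\nabla^2\log r$. In our frame,
$$\frac{r^2}{\xi^2}\operatorname{tr}\big((\nabla X)^2\big)=(\rho+e)^2+2s|Z|^2+|B+cI|^2,$$
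$$\frac{r^2}{\xi^2}\operatorname{Ric}_\mu(X,X)=(n-d)c^2+\big[(m-1)K-(D-1)\big]y^2.$$
By (7), the sum of these two expressions is
$$(\rho+e)^2+\frac{(D\rho-e)^2}D+2s|Z|^2+Q=n\rho^2+\frac nDe^2+2s|Z|^2+Q.$$
Next, $\operatorname{div}_\mu(PX)=\langle X,\nabla P\rangle+nP^2$. Finally, $r\langle\nabla_\nu W,\nu\rangle=-s\langle Z,W\rangle$ gives
$$\operatorname{div}_\mu\Big(\frac{\xi^2}rW\Big)=\frac{\xi^2}{r^2}\big[\mathcal DW+(2-s)\langle Z,W\rangle\big].$$
Combining these proves the lemma. ∎

Now let $v$ come from a solution of (1), and work on the open set $O=\{\xi>0\}$. Differentiating (4) gives

$$r\nabla\log P=\omega(e\nu+Z),\qquad \omega=\frac{p'\xi^{p'}}{1+\xi^{p'}}\in(0,p').\tag{8}$$

It follows that $\langle X,\nabla P\rangle=\langle\nabla v,V_0\rangle/v$. The weight $v^{-D}$ therefore cancels the first term in Lemma 5.

For $\sigma\in\mathbb R$ and a smooth function $F>0$ on $O$, set $\Pi=Fv^{-D}P^\sigma$ and $V=\Pi V_0$. Then $\operatorname{div}_\mu V=\Pi\xi^2r^{-2}\mathcal E$, where

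$$\begin{aligned}\mathcal E={}&\Big(\frac nD+\sigma\omega\Big)e^2+s(2+\sigma\omega)|Z|^2+(2+\sigma\omega-s)\langle Z,W\rangle\\&+Q+\mathcal DW+\langle r\nabla\log F,\,e\nu+sZ+W\rangle.\end{aligned}\tag{9}$$

### 4.2 A rigidity criterion

**Proposition 6.** *Suppose that $F$ is bounded, that $\sigma>-1$, and that $k:=2(p-1)+\sigma p$ satisfies $0\le k<n-2$. Suppose that, for some constant $c_0>0$,*

$$\mathcal E\ge c_0(e^2+|Z|^2+|W|^2)\quad\text{on }O.\tag{10}$$

*Then $\mathcal E\equiv0$ on $O$. If in addition $y\equiv0$ on $O$, then $u=u_t$ for some $t>0$.*

*Proof.* By (10), $|V|^2\le C\,\Pi\xi^2\operatorname{div}_\mu V$. For Lipschitz $\phi$ with compact support in $O$, integration by parts and Young's inequality give

$$\int_O\phi^2\operatorname{div}_\mu V\,d\mu\le C\int_O\Pi\xi^2|\nabla\phi|^2d\mu.\tag{11}$$

This extends to all $\phi\in C_c^\infty(\mathbb R^d\setminus\{0\})$. To see this, apply (11) to $\phi\,\chi(\xi/\varepsilon)$, where $\chi$ is smooth, $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. The additional error is at most
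$$C_\phi\int_{\operatorname{supp}\phi\,\cap\{\varepsilon<\xi<2\varepsilon\}}|\nabla\xi|^2d\mu,$$
which tends to $0$ by Lemma 3.

If $\sigma<0$, use $P\ge|\nabla v|^p/(p'v)$. If $\sigma\ge0$, use $P\le Cv^{p-1}r^{-p}$, which follows from Lemma 3. In both cases the gradient bound gives
$$\Pi\xi^2\le Cv^{k-\sigma-D}r^{-k}.$$
The exponent of $v$ is negative. A cutoff on $\{R<r<2R\}$ therefore contributes at most
$$CR^{n-2-k}\Big(\inf_{R<r<2R}v\Big)^{k-\sigma-D}$$
to (11).

As $R\to\infty$, this is $O(R^{-1-\sigma})$, because $v\ge r/C$. As $R\to0$, it tends to zero, because $k<n-2$ and $v\ge r^\varepsilon/C_\varepsilon$ for every $\varepsilon>0$. Hence $\mathcal E\equiv0$, and so $e=0$ and $Z=0$.

If $y\equiv0$ on $O$, then $v$ is radial. By (4), $r^D\langle X,\partial_r\rangle$ is strictly increasing, so $O$ omits at most one sphere. By (8) and continuity, $P$ is a constant $t>0$. On centered spheres $B=0$, so (7) gives $\rho=c$. Thus $c=1$ and $\xi=tr$. Now (4) gives $v=(1+(tr)^{p'})/(p't)$, which means $u=u_t$. ∎

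### 4.3 Proof of Theorem 1, except for p near 1 in case 1

Take $F=1$. Choose $\sigma_*<0$ slightly larger than $-\frac n{Dp'}$. That limiting value exceeds $-1$ because $p<n$, and it corresponds to $k=(p-1)\frac{n-2}{n-1}\in(0,n-2)$. So $\sigma_*$ is admissible in Proposition 6. Moreover, $\frac nD+\sigma_*\omega$ is bounded below by a positive constant.

**Case 3.** Here $d\ge3$ and $Q\ge\lambda|B|^2$. Take $W=0$ and $\sigma=\sigma_*$. Then (10) holds, so $e$, $Z$ and $B$ vanish on $O$. By (7), $\rho=c$. Taking tangential gradients of this identity gives $\rho U=BU=0$. Thus $y\equiv0$, and $u=u_t$.

**Case 2.** Take $W$ from Lemma 4, with $\Theta=d$. The hypothesis on $p$ says $s\le8\Theta$. With $J=2+\sigma\omega$,
$$\mathcal E\ge\Big(\frac nD+\sigma\omega\Big)e^2+sJ|Z|^2+(J-s)\langle Z,W\rangle+\Theta|W|^2,$$
and the inequality is strict where $y\ne0$. The form in $(Z,W)$ is positive definite if $(J-s)^2<4\Theta sJ$.

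- If $p\le2$, take $\sigma=0$. Then $k\le2<n-2$ and $J=2$. The inequality $(2-s)^2<8\Theta s$ holds for $1\le s\le8\Theta$.
- If $p>2$, take $\sigma=\sigma_*$. Then $J\in[\frac34,2]$ and $\frac1d<s<1$. Hence $J/s+s/J\le2d+\frac43<4\Theta+2$, which is the required inequality, uniformly in $J$.

So (10) holds and $\mathcal E\equiv0$. Strictness forces $y\equiv0$, and $u=u_t$.

**Case 1 with $s\le8D$.** We may assume $d_0\ge101$. For $p>2$, case 2 applies. For $p\le2$, repeat its proof with $\Theta=D$.

## 5. Exponents close to 1

It remains to prove case 1 when $s\ge D$. The obstacle is the large term $-s\langle Z,W\rangle$ in (9). We cancel it exactly by the choice of $F$.

In this section $m$ is large. The constants $C,c_1>0$ are absolute: they do not depend on $d$, $n$, $p$, $\alpha$ or $u$. Put
$$\iota=\frac1m,\qquad \delta=\frac1D<\iota,\qquad \epsilon=\frac\lambda{m-1},\qquad \sigma=\frac D2.$$
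Since $p\le1+\delta$, this $\sigma$ is admissible in Proposition 6.

### 5.1 The cancellation

Introduce the variables
$$\zeta=D\log\rho,\qquad \eta=D(1-c),\qquad \theta=D(\rho-c)=T+e,\qquad Y=Dy^2.$$
We regard $c=1-\delta\eta$, $\theta=\eta+(\exp(\delta\zeta)-1)/\delta$ and $Y=2\eta-\delta\eta^2$ as functions of $(\zeta,\eta)$. They extend smoothly to $\delta=0$.

Given a smooth function $f(\zeta,\eta)$, write $g=f_\zeta$, $h=f_\eta$ and $\Gamma=g-\theta h$. Set
$$F=\exp(\epsilon f/D),\qquad W=\epsilon\big[gU-h(B+eI)U\big]=\epsilon\big[h(TI-B)U+\Gamma U\big],$$
$$W_\zeta=\epsilon\big[h_\zeta(TI-B)U+\Gamma_\zeta U\big].$$

From (3), (8) and the definitions,
$$r\nabla\log\rho=U-\delta\theta\,\nu+(\omega-1)(e\nu+Z),\qquad r\nabla c=BU+\big(y^2+s\langle Z,U\rangle\big)\nu.$$
Consequently, the last term of (9) equals
$$\epsilon g(\omega-1)\big(e^2+s|Z|^2+\langle Z,W\rangle\big)+s\langle Z,W\rangle+|W|^2+\epsilon e\big(h\langle U,W\rangle-\delta(g\theta+hY)\big).$$
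This contains the required term $+s\langle Z,W\rangle$.

We compute $\mathcal DW$ from (5) and the chain rule. Our $g$ and $h$ will be bounded by an absolute constant. The coefficient of $K$ in $\mathcal E$ is then $(m-1)y^2(1+\epsilon hc)\ge0$, so we may replace $K$ by $K_0$.

Write $B=\iota TI+B_0$ with $B_0$ trace-free, and let $b_1=\langle Be_1,e_1\rangle$. At $K=K_0$ we have $Q=|B_0|^2+\epsilon(1-\iota)(T^2-Y)$. Put $\tau=\sigma\omega+\epsilon g(\omega-1)$. Using $|W|^2+\epsilon eh\langle U,W\rangle\ge-\epsilon^2h^2e^2$, we obtain

$$\begin{aligned}\mathcal E\ge{}&\Big(\frac nD+\tau-\epsilon^2h^2\Big)e^2+|B_0|^2+\epsilon\mathcal R\\&+s(2+\tau)|Z|^2+\big\langle Z,(2+\tau)W+(\omega-1)DW_\zeta\big\rangle,\end{aligned}\tag{12}$$

where

$$\begin{aligned}\mathcal R={}&(1-\iota)(1-hc)(T^2-Y)+hc|B_0|^2-c\Gamma T-\delta(g\theta+hY)e\\&+Y\Big[(1-2\delta)\big(h(T-b_1)+\Gamma\big)+h_\zeta(T-b_1)+\Gamma_\zeta\\&\qquad\quad-h_\eta\big(b_1(T-b_1)-|j|^2\big)-\Gamma_\eta b_1\Big].\end{aligned}\tag{13}$$

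Substitute $T=\theta-e$ and $b_1=\iota T+\langle B_0e_1,e_1\rangle$. Then $\mathcal R$ is a polynomial of degree at most two in $\Xi=(e,B_0)$, with coefficients depending on $(\zeta,\eta)$.

**Lemma 7.** *For $m$ large, there are a smooth $f$, bounded above and with $|g|,|h|\le C$, and a function $\mathcal N(\zeta,\eta)\ge0$ vanishing only at the origin, such that*

$$\mathcal R\ge c_1\mathcal N-C|\Xi|^2,\qquad D\big(|W|^2+|W_\zeta|^2\big)\le C\epsilon^2(\mathcal N+|\Xi|^2).\tag{14}$$

We first finish the proof of Theorem 1. For $m$ large we have $\epsilon|g|\le\frac14$, so
$$\frac nD+\tau\ge\frac34,\qquad 1+\frac{D\omega}4\le2+\tau\le3+D\omega.$$
Since $\omega<s+1$ and $s\ge D$,
$$\frac{2+\tau}s\le9D,\qquad \frac{(\omega-1)^2D^2}{s(2+\tau)}\le9D.$$
By Young's inequality, the second line of (12) is at least $\frac s2|Z|^2-9D(|W|^2+|W_\zeta|^2)$.

Because $\epsilon\le\frac1{m-1}$, (14) gives, for $m$ above an absolute constant,
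$$\mathcal E\ge\tfrac12|\Xi|^2+\tfrac s2|Z|^2+\tfrac12c_1\epsilon\,\mathcal N.$$
Together with (14), this implies (10). Hence $\mathcal E\equiv0$, so $\mathcal N\equiv0$ and $y\equiv0$. Proposition 6 gives $u=u_t$.

### 5.2 Proof of Lemma 7

**Step 1: the limit $\iota=\delta=0$.** Here $\theta=\zeta+\eta$ and $Y=2\eta$. At $\Xi=0$, formula (13) reduces to
$$\mathcal R^0=\theta^2-Y+g(Y-\theta)+Yg_\zeta.$$

Put $x=\zeta+3\eta$ and
$$f_1=4\log\cosh(x/2)-2x+7\tanh\eta,\qquad f^0=2\zeta+\varphi f_1.$$
Here $\varphi$ is a fixed smooth cutoff, rescaled to equal $1$ for $|(\zeta,\eta)|\le R$ and $0$ for $|(\zeta,\eta)|\ge2R$. We examine $\mathcal R^0$ for $f=f^0$ on the half-plane $\eta\geq0$.

For $|(\zeta,\eta)|\le R$, let $t=\tanh(x/2)$. Then $g=2t$ and $g_\zeta=1-t^2$, so
$$\mathcal R^0=\big(Y-(x-2t)-\tfrac12t^2\big)^2+(x-2t)\,t\,(2-t)-\tfrac14t^4.$$
Since $(x-2t)t\ge\frac23t^4$, the last two terms sum to at least $\frac5{12}t^4$. Thus $\mathcal R^0>0$ except at the origin. Near the origin it is bounded below by a positive multiple of $Y^2+x^4$, and hence of $\eta^2+\zeta^4$.

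Now let $|(\zeta,\eta)|\ge R$. We have $|f_1|\le C+4\max(-x,0)$, and the derivatives of $f_1$ are bounded. So $g$ and $g_\zeta$ are bounded independently of $R$.

- If $|\theta|\ge\eta/2$, then $|\theta|\ge R/4$ and $\mathcal R^0\ge\theta^2-C|\theta|$.
- If $|\theta|<\eta/2$, then $x\ge\eta\ge R/2$. Hence $g=2+O(1/R)$ and $g_\zeta=O(1/R)$, so $\mathcal R^0\ge\theta^2-3|\theta|+Y/2$.

Fix an absolute $R\ge200$ so large that both lower bounds are positive. On the compact set $\mathcal K=\{\eta\ge0,\ |(\zeta,\eta)|\le2R\}$ we then have

$$\mathcal R^0\ge C^{-1}(\zeta^4+\eta^2).\tag{15}$$

**Step 2: definition of $f$.** Fix a smooth function $\hat g:\mathbb R\to[0,2]$ equal to $2$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Set
$$f=\int_0^\zeta\hat g(\delta t)\,dt+\varphi\,\big(f_1+(A_1-3)\zeta\eta+A_2\zeta^3\big),$$
$$A_1=1+\frac{2(1-\iota)(1-2\delta)}{1+2\iota},\qquad A_2=\frac{\iota A_1}3+\frac\delta6.$$
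Then $f$ is bounded above and $|g|,|h|\le C$. On $\mathcal K$, the integral equals $2\zeta$ for large $m$, and $f$ reduces to $f^0$ at $\iota=\delta=0$.

**Step 3: the estimates on $\mathcal K$.** Here we take $\mathcal N=\zeta^4+\eta^2$. Give $\zeta$ weight $1$ and $\eta$ weight $2$. Let $O_i$ denote a smooth function whose Taylor expansion at the origin contains only monomials of weight at least $i$. Then
$$f=\eta+\tfrac12\zeta^2+A_1\zeta\eta+A_2\zeta^3+O_4,$$
$$h=1+A_1\zeta+O_2,\qquad \Gamma=(A_1-1)\eta-(1-\iota)A_1\zeta^2+O_3.$$
Inserting these into (13), the terms in $\zeta^3$ cancel, and
$$\mathcal R|_{\Xi=0}=\big[2(1-\iota)(1-2\delta)-(1+2\iota)(A_1-1)\big]\zeta\eta+O_4=O_4.$$

This holds for all small $(\iota,\delta)$, and all coefficients are smooth in $(\zeta,\eta,\iota,\delta)$. Taylor's theorem therefore gives
$$\big|\mathcal R|_{\Xi=0}-\mathcal R^0\big|\le C\iota\,\mathcal N\quad\text{on }\mathcal K.$$

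By (13), the coefficients of the part of $\mathcal R$ linear in $\Xi$ are $O_2$. That part is therefore bounded by $C\sqrt{\mathcal N}\,|\Xi|$. The quadratic part is bounded by $C|\Xi|^2$. With (15) and Young's inequality, this proves the first estimate in (14).

For the second estimate, note that $|(TI-B)U|\le y(2|T|+|B_0|)$, and that $\theta$, $\Gamma$ and $\Gamma_\zeta$ vanish at the origin. Hence
$$D(|W|^2+|W_\zeta|^2)\le C\epsilon^2Y(\zeta^2+\eta^2+|\Xi|^2)\le C\epsilon^2(\mathcal N+|\Xi|^2).$$

**Step 4: the estimates outside $\mathcal K$.** Here we take $\mathcal N=\theta^2+Y$. We have $h=0$, $\Gamma=g=\hat g(\delta\zeta)$ and $|g_\zeta|\le C\delta$. The second estimate in (14) is immediate, and
$$\mathcal R=(1-\iota)(T^2-Y)-cgT-\delta g\theta e+Y\big((1-2\delta)g+g_\zeta\big).$$

For large $m$,
$$(1-\iota)T^2-2|T|\ge\tfrac34T^2-5\ge\tfrac38\theta^2-\tfrac34e^2-5.$$
If $\zeta\le D$, then $g=2$ and $g_\zeta=0$. If $\zeta\ge D$, then $\theta\ge D\ge Y$, so $Y\le\delta\theta^2$. In both cases,
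$$\mathcal R\ge\tfrac14\mathcal N-e^2-5.$$

It remains to show that $\mathcal N\ge40$ outside $\mathcal K$. Suppose $\mathcal N<40$. Then $c^2\ge1-40\delta$ and $c=\rho-\delta\theta\ge-7\delta$, so $c>0$. Hence $\eta\le Y\le40$ and $D|\rho-1|=|\theta-\eta|\le47$. This gives $|\zeta|\le94$, so the point lies in $\mathcal K$.

Thus $\mathcal R\ge\frac18\mathcal N-e^2$ outside $\mathcal K$. This proves Lemma 7 and completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

We follow Reilly's method [16], with Lemma 4 in place of nonnegative curvature.

Up to constant factors, the two functionals are $\mu(\Omega)$ and the weighted area $|S|$ of $S=\partial\Omega$ in the cone. Stationarity therefore means that $H$ is constant on $S$. All boundary integrals below use weighted area, and $\nu$ is the outer normal.

By (5), the weighted tangential divergence of $rU$ is $D-Hrc$. Also $\operatorname{div}_\mu(r\partial_r)=n$. Integrating these two identities gives

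$$D|S|=nH\mu(\Omega).\tag{16}$$

In particular, $H>0$.

Solve $\operatorname{div}_\mu\nabla v=n$ with zero boundary values on $\Omega\cap\{r>\varepsilon\}$. By the maximum principle, $\frac12(r^2-\max_{\overline\Omega}r^2)\le v\le0$. Letting $\varepsilon\to0$ gives a bounded solution that is smooth on $\overline\Omega\setminus\{0\}$ and vanishes on $S$. Interior estimates give $\xi=|\nabla v|\le C/r$, and Hopf's lemma gives $\xi>0$ on $S$. The flux through $\{r=\varepsilon\}$ is $O(\varepsilon^{n-2})$, so $\int_S\xi=n\mu(\Omega)$.

Apply Lemma 5 with $p=2$, $P\equiv1$, and $W$ from Lemma 4. On $\{\xi>0\}$,
$$\operatorname{div}_\mu V_0\ge\frac{\xi^2}{r^2}\Big[\frac nDe^2+2|Z|^2+\langle Z,W\rangle+d|W|^2\Big],$$
with strict inequality where $y\ne0$. On $S$ we have $\langle V_0,\nu\rangle=\xi(D-H\xi)$.

Cut off the critical set and the origin as in Proposition 6. The error at the origin is $O(\varepsilon^{n-4})$, which tends to $0$ by (A). By the Cauchy–Schwarz inequality and (16),
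$$0\le\frac12\int_{\{\xi>0\}}\operatorname{div}_\mu V_0\,d\mu\le\int_S\xi(D-H\xi)\le nD\mu(\Omega)-H\frac{n^2\mu(\Omega)^2}{|S|}=0.$$

Hence $y=0$ near $S$, so every component of $S$ is a centered sphere. On such a sphere $H=\pm D/r$. Since $H$ is one positive constant, $S$ is a single sphere and $\Omega$ is a centered ball. ∎

## References

1. M. Badiale, M. Guida, S. Rolando, *Compactness and existence results for the p-Laplace equation*, arXiv:1609.05556.
2. M. Badiale, M. Guida, S. Rolando, *Radial quasilinear elliptic problems with singular or vanishing potentials*, arXiv:2201.10496.
3. V. Felli, M. Schneider, *Perturbation results of critical elliptic equations of Caffarelli–Kohn–Nirenberg type*, J. Differential Equations 191 (2003), 121–142.
4. P. Caldiroli, R. Musina, *Symmetry breaking of extremals for the Caffarelli–Kohn–Nirenberg inequalities in a non-Hilbertian setting*, Milan J. Math. 81 (2013), 421–430.
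5. J. Dolbeault, M. J. Esteban, M. Loss, *Rigidity versus symmetry breaking via nonlinear flows on cylinders and Euclidean spaces*, Invent. Math. 206 (2016), 397–440.
6. S. Fan, G.-D. Li, J. Zhang, *Symmetry and symmetry breaking for the general-p Caffarelli–Kohn–Nirenberg inequality*, arXiv:2611.38792.
7. G. Ciraolo, R. Corso, *Symmetry for positive critical points of Caffarelli–Kohn–Nirenberg inequalities*, Nonlinear Anal. 216 (2022), 112683.
8. G. Ciraolo, C. C. Polvara, *On the classification of extremals of Caffarelli–Kohn–Nirenberg inequalities*, arXiv:2410.09478.
9. Y. R.-Y. Zhang, *Critical p-Laplace equations with monotone coefficients: Liouville classification and a Schoen-type Harnack inequality*, arXiv:2608.09113.
10. J. Serrin, H. Zou, *Cauchy–Liouville and universal boundedness theorems for quasilinear elliptic equations and inequalities*, Acta Math. 189 (2002), 79–142.
11. Q. Ou, *On the classification of entire solutions to the critical p-Laplace equation*, arXiv:2210.05141.
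12. J. Serrin, *Local behavior of solutions of quasi-linear equations*, Acta Math. 111 (1964), 247–302.
13. P. Tolksdorf, *Regularity for a more general class of quasilinear elliptic equations*, J. Differential Equations 51 (1984), 126–150.
14. P. Poláčik, P. Quittner, P. Souplet, *Singularity and decay estimates in superlinear problems via Liouville-type theorems, I*, Duke Math. J. 139 (2007), 555–579.
15. A. Cianchi, V. Maz'ya, *Second-order two-sided estimates in nonlinear elliptic problems*, Arch. Ration. Mech. Anal. 229 (2018), 569–599.
16. R. C. Reilly, *Applications of the Hessian operator in a Riemannian manifold*, Indiana Univ. Math. J. 26 (1977), 459–472.
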